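# Knaster's problem on dendroids, and the dendroids that are absolute retracts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every dendroid admits arbitrarily small retractions onto finite trees, and that these retractions can preserve finitely many prescribed subcontinua. This gives a complete proof of the affirmative answer to Knaster's problem, in a stronger form than the one announced by Cauty in 2008. We also show that a dendroid is an absolute retract for hereditarily unicoherent continua if and only if it has the property of Kelley. Finally, we exhibit a Kelley dendroid that is not an inverse limit of trees with confluent bonding maps.

## 1. Introduction

A *continuum* is a nonempty compact connected metric space. It is *hereditarily unicoherent* if the intersection of any two subcontinua is connected. A *dendroid* is an arcwise connected, hereditarily unicoherent continuum. A *tree* is a point or a compact connected one-dimensional polyhedron with no simple closed curve. Maps are continuous, and $d(f,g)$ is the supremum distance.

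### Knaster's problem

When dendroids were introduced in 1958–59, Knaster regarded them as the arcwise connected curves that can be retracted onto trees by moving points arbitrarily little. Whether every dendroid has this property became a classical problem of continuum theory; see [Ch] and [Na, 10.58].

The best published results we know are Fugate's, from 1971: the answer is yes for fans [F1] and for smooth dendroids [F2]. In a 2008 conference abstract, Cauty [Ca] announced the general affirmative answer, with the tree containing a prescribed tree, together with Corollary 1 below. To our knowledge no proof has been published, and we have not seen his argument. Recent work such as [Ki] still uses only Fugate's two cases.

**Theorem A.** *Let $X$ be a dendroid, let $K_1,\dots,K_n$ be subcontinua of $X$, and let $\varepsilon>0$. There are a tree $T\subseteq X$ and a retraction $r:X\to T$ such that*
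$$d(r,\mathrm{id}_X)<\varepsilon\qquad\text{and}\qquad r(K_i)\subseteq K_i\quad(i=1,\dots,n).$$

Taking singletons among the $K_i$, we can make $T$ contain any finite set, and hence any given tree in $X$. This special case is the statement announced in [Ca].

**Corollary 1.** *Every dendroid $X$ is homeomorphic to the inverse limit of an increasing sequence of trees in $X$ whose bonding maps are retractions.*

**Corollary 2.** *If $X$ is a dendroid, then its cone, its suspension, and its hyperspaces $2^X$ and $C(X)$ have the fixed point property. So does every Cartesian product of dendroids and spaces of these four kinds.*

The passage from small retractions to fixed points is classical [F1, F2, EF].

### Confluent maps and absolute retracts

A surjection $f$ between continua is *confluent* if, for every subcontinuum $Q$ of the range, each component of $f^{-1}(Q)$ maps onto $Q$. A continuum is *Kelley* if, whenever $K$ is a subcontinuum and $x_n\to x\in K$, there are subcontinua $K_n\ni x_n$ converging to $K$ in the Hausdorff metric. It is an *absolute retract for a class* of continua if each copy of it in a member of the class is a retract of that member.

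J. J. Charatonik, W. J. Charatonik and Prajs proved the following.

- **(P1)** Inverse limits of trees with confluent bonding maps are absolute retracts for hereditarily unicoherent continua [CCP2].
- **(P2)** A dendroid is such an absolute retract if and only if it embeds as a retract in the Mohler–Nikiel universal smooth dendroid $\mathbf M$ [CCP2].
- **(P3)** Every absolute retract for dendroids is Kelley [CCP1].

Their work raised two questions (see also the problem list [Pr]). Is every Kelley dendroid an absolute retract for hereditarily unicoherent continua? Is it even an inverse limit of trees with confluent bonding maps? Both answers are yes for fans, by [CC] and (P1). We know of no earlier answer in general.

This theory motivated W. J. Charatonik, Kwiatkowska, Roe and Yang [CKRY]. They obtained $\mathbf M$ from a projective Fraïssé limit of trees with confluent epimorphisms. They also found a new Kelley dendroid $|\mathbb T_{\mathcal C}|$ and asked whether it is universal for smooth dendroids. We answer these three questions.

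**Theorem B.** *The dendroid $|\mathbb T_{\mathcal C}|$ contains a copy of every smooth dendroid. For a dendroid $X$ the following are equivalent:*

1. *$X$ is Kelley;*
2. *$X$ is an absolute retract for hereditarily unicoherent continua;*
3. *$X$ is an absolute retract for dendroids;*
4. *$X$ is homeomorphic to a retract of $\mathbf M$;*
5. *$X$ is homeomorphic to a retract of $|\mathbb T_{\mathcal C}|$.*

**Theorem C.** *There is a Kelley dendroid that is not an inverse limit of trees with confluent bonding maps.*

### Method and standard facts

As in [IS, CKRY], we work with graphs on compact zero-dimensional spaces. Here, however, the graph records the dendroid at one fixed scale: its vertices are small subcontinua. Arcwise connectedness then becomes connectedness by *finite* paths. We take a counterexample that is minimal together with a connected set of bad base vertices, and reach a contradiction by Baire category. Lemma 2.3 is a discrete form of Borsuk's lemma on rays in dendroids [Bo]. The category argument is in the spirit of Minc's theorem on bottlenecks [Mi].

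We use these standard facts.

- In a dendroid, two distinct points are joined by a unique arc, which lies in every subcontinuum containing them. The arcs joining the points of a finite set form a tree.
- Trees are absolute retracts for metric spaces, and their subcontinua are trees.
- **Cook's theorem** [Co]. Every dendroid is *tree-like*: it admits maps onto trees with fibres of arbitrarily small diameter.

## 2. A retraction theorem for compact graphs

In Sections 2 and 3, graphs are undirected and have no loops. A *homomorphism* sends adjacent vertices to adjacent vertices. Sets of vertices carry the induced graph structure.

Call a graph $G=(V,E)$ *arboreal* if $V$ is a nonempty compact metric space, $E$ is closed in $V^2$, and:

- **(G1)** any two vertices are joined by a finite path;
- **(G2)** for each $m\ge1$ there is a locally constant homomorphism $q_m$ from $G$ into a finite graph without cycles, whose fibres have diameter less than $1/m$.

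**Theorem 2.1.** *Let $G$ be arboreal and let $Z_1,\dots,Z_k\subseteq V$ be closed. There is a locally constant homomorphism $\rho:G\to G$ such that $\rho\circ\rho=\rho$ and $\rho(Z_i)\subseteq Z_i$ for all $i$.*

The image of such a $\rho$ is finite and connected. For the rest of this section, fix $G$, the maps $q_m$, and the sets $Z_i$.

### Convex sets

Each finite set is mapped injectively by $q_m$ for large $m$. Hence $G$ has no cycles, and any two vertices $u,v$ are joined by a unique path $[u,v]$. Write $\ell(u,v)$ for its number of edges. Since $E$ is closed and $V$ is compact,
$$\{(u,v):\ell(u,v)\le n\}\ \text{ is closed for every }n.\tag{1}$$

Call a nonempty set of vertices *convex* if it is connected as a graph. Equivalently, it contains $[u,v]$ whenever it contains $u$ and $v$.

If $K$ is convex, then $q_m(K)$ is a finite connected graph without cycles. Each of its edges is the image of an edge of $K$, because those images already form a connected spanning subgraph.

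**Lemma 2.2.** *Let $K$ be closed and convex. Let $B_m\subseteq q_m(K)$ be nonempty and connected, and put $L_m=K\cap q_m^{-1}(B_m)$. Every Hausdorff limit $L$ of a subsequence of $(L_m)$ is convex. In particular, the closure of a convex set is convex.*

*Proof.* Let $u,v\in L$ and $w\in[u,v]$. Take $j$ such that $q_j$ is injective on $[u,v]$. The fibres of $q_j$ are clopen. So, for large $m$ in the subsequence, $q_j(L_m)=q_j(L)$ and $q_j$ is constant on the fibres of $q_m$.

Thus $q_j$ induces a homomorphism $q_m(K)\to q_j(K)$ carrying $B_m$ onto $q_j(L)$. Hence $q_j(L)$ is connected and contains the path $q_j([u,v])$. So $w$ is within $1/j$ of $L$. Since $j$ can be arbitrarily large, $w\in L$.

For the last assertion, given a convex set $C$, take $K=V$ and $B_m=q_m(C)$. Then $L_m\to\overline C$. ∎

**Lemma 2.3.** *The graph $G$ contains no infinite path $v_0,v_1,\dots$ of distinct vertices. Every chain of convex sets, closed or not, has nonempty intersection.*

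*Proof.* Suppose there is such a path, and let $R_j=\overline{\{v_j,v_{j+1},\dots\}}$. These sets are compact, convex and decreasing. Choose $z\in\bigcap_jR_j$, and choose $i$ minimizing $\ell(z,v_i)$. For $j\ge i$, the path $[z,v_j]\subseteq R_j$ contains $v_i,\dots,v_j$. Hence $R_j=R_i$.

By (G1), (1) and Baire's theorem, some set $\{v\in R_i:\ell(v_i,v)\le n\}$ has nonempty interior in $R_i$. It therefore meets the dense subset $\{v_j:j>i+n\}$. This is impossible, since $\ell(v_i,v_j)=j-i$.

Now let $(S_\lambda)$ be a chain of convex sets. Fix a vertex $p$, and let $s_\lambda$ be the vertex of $S_\lambda$ nearest to $p$ with respect to $\ell$. Every path from $p$ to $S_\lambda$ passes through $s_\lambda$, so the paths $[p,s_\lambda]$ are nested. By the first assertion there is a longest one, say $[p,s_\mu]$. If $S_\lambda\subseteq S_\mu$, then $s_\lambda=s_\mu$. Otherwise $S_\lambda\supseteq S_\mu$. In both cases $s_\mu\in S_\lambda$. ∎

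### Admissible maps

Let $L\subseteq V$ be closed. Call $f:L\to V$ *admissible* if it is a locally constant homomorphism and $f(L\cap Z_i)\subseteq Z_i$ for all $i$. The image need not lie in $L$. Restrictions of admissible maps to closed subsets are admissible.

**Lemma 2.4.** *An admissible map on $L$ extends to an admissible map on a clopen neighbourhood of $L$.*

*Proof.* For large $m$, the map is constant on the intersection of $L$ with each fibre of $q_m$. It therefore extends to a locally constant function $F:V\to V$. The set
$$\{(u,v)\in E:(F(u),F(v))\notin E\}$$
is compact and misses $L^2$. Each set $\{v\in Z_i:F(v)\notin Z_i\}$ is compact and misses $L$. So $F$ is admissible on $q_j^{-1}(q_j(L))$ for large $j$. ∎

For a closed convex set $K$, define
$$\operatorname{Bad}(K)=\{x\in K:\text{ no admissible map }K\to V\text{ fixes }x\}.$$
If $L\subseteq K$ are closed and convex, then $\operatorname{Bad}(L)\subseteq\operatorname{Bad}(K)$.

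### Proof of Theorem 2.1

It suffices to show that $\operatorname{Bad}(V)=\emptyset$. Indeed, there is then an admissible $f:V\to V$. Its image is finite, so its positive iterates form a finite semigroup. An idempotent iterate is the required $\rho$.

Suppose that $\operatorname{Bad}(V)\neq\emptyset$.

**Step 1: a minimal counterexample.** Consider pairs $(K,S)$, where $K$ is closed and convex and $S$ is a component of the graph $\operatorname{Bad}(K)$. In particular, $S$ is convex. Order the pairs by inclusion in both coordinates.

Let $(K_\lambda,S_\lambda)$ be a chain. By Lemma 2.3 there is $x\in\bigcap S_\lambda$. The set $K_*=\bigcap K_\lambda$ is closed and convex. An admissible map on $K_*$ fixing $x$ would extend to a neighbourhood of $K_*$, by Lemma 2.4. By compactness that neighbourhood contains some $K_\lambda$, contradicting $x\in\operatorname{Bad}(K_\lambda)$.

Thus $x\in\operatorname{Bad}(K_*)$. The component of $\operatorname{Bad}(K_*)$ containing $x$ lies in every $S_\lambda$, so the chain has a lower bound.

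By Zorn's lemma, fix a minimal pair $(K,S)$. It has the following property.

> **(M)** If $L\subseteq K$ is closed and convex, and $y\in\operatorname{Bad}(L)$ is adjacent to a vertex of $S$, then $y\in S$ and $L=K$.

Indeed, $y\in\operatorname{Bad}(K)$, so $y\in S$. The component of $\operatorname{Bad}(L)$ containing $y$ then lies in $S$, and minimality gives $L=K$.

**Step 2: choice of a base vertex.** By (G1), (1) and Baire's theorem, there are $x\in S$, $n\ge0$ and a nonempty relatively open set $O\subseteq K$ such that
$$\ell(x,a)\le n\quad\text{for all }a\in O.\tag{2}$$
Among all such triples $(x,n,O)$, choose one with $n$ least.

**Step 3: an unsolvable branch.** Let $m$ be so large that the fibre of $q_m$ through $x$ misses every $Z_i$ that does not contain $x$. For a neighbour $b$ of $q_m(x)$ in $q_m(K)$, let $B(b)$ be the component of $q_m(K)\setminus\{q_m(x)\}$ containing $b$. Call $b$ *solvable* if some admissible map on $K\cap q_m^{-1}(B(b))$ sends every vertex of $K\cap q_m^{-1}(b)$ to a neighbour of $x$.

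Suppose every such $b$ is solvable. Combine the corresponding maps with the constant map to $x$ on $K\cap q_m^{-1}(q_m(x))$. Their domains form a finite clopen partition of $K$. Each edge of $K$ either lies over one $B(b)$, or joins the fibre over $q_m(x)$ to the fibre over some $b$. So the combined map is admissible. It fixes $x$, contradicting $x\in\operatorname{Bad}(K)$.

Hence for each large $m$ there is an unsolvable neighbour $b_m$. Put
$$L_m=K\cap q_m^{-1}(B(b_m)).$$

**Step 4: these branches converge to $K$.** Choose adjacent vertices $x_m,y_m\in K$ with $q_m(x_m)=q_m(x)$ and $q_m(y_m)=b_m$. Pass to a subsequence along which $y_m\to y$ and $L_m\to L$. Since $x_m\to x$ and $E$ is closed, $y$ is adjacent to $x$. Also $y\in L\subseteq K$, and $L$ is closed and convex by Lemma 2.2.

We claim that $y\in\operatorname{Bad}(L)$. Otherwise Lemma 2.4 gives an admissible map $f$ on a clopen neighbourhood $W$ of $L$ with $f(y)=y$. For large $m$ we have $L_m\subseteq W$. The fibres $q_m^{-1}(b_m)$ converge to $\{y\}$ and $f$ is locally constant, so eventually $f$ equals $y$ on the whole fibre. Then $f|_{L_m}$ makes $b_m$ solvable, a contradiction.

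By (M), $y\in S$ and $L=K$.

**Step 5: the contradiction.** Let $a\in O$. Since $L_m\to K$, there are $a_m\in L_m$ with $a_m\to a$. For large $m$ we have $a_m\in O$, so $\ell(x,a_m)\le n$.

The image of $[x,a_m]$ is a walk in $q_m(K)$ from $q_m(x)$ into $B(b_m)$. It must visit $b_m$. Thus $[x,a_m]$ contains a vertex $z_m\ne x$ with $q_m(z_m)=b_m$. Consequently $n\ge1$ and $\ell(z_m,a_m)\le n-1$. Since $z_m\to y$, (1) gives $\ell(y,a)\le n-1$.

This holds for every $a\in O$, and $y\in S$. So $(y,n-1,O)$ satisfies (2), contradicting the choice of $n$. ∎

## 3. Proof of Theorem A

We may assume that $X$ is nondegenerate. It suffices to obtain $d(r,\mathrm{id})<2\varepsilon$.

### The graph of a dendroid

By Cook's theorem, take a map $\pi$ of $X$ onto a tree, with fibres of diameter less than $\varepsilon$. Triangulate the tree so finely that the preimage of each closed vertex star has diameter less than $\varepsilon$. Give the vertices types $0$ and $1$ so that adjacent vertices have different types.

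For a vertex $p$, let $Y_p$ be the preimage under $\pi$ of the set where the barycentric coordinate of $p$ is at least $1/3$. The sets $Y_p$ are closed and have diameter less than $\varepsilon$. Their interiors cover $X$, and those of the same type are pairwise disjoint. Let $A_i$ be the union of those of type $i$.

Let $V_i$ be the space of components of $A_i$, with the quotient topology. It is compact, metrizable and zero-dimensional. Fix a metric on the disjoint union $V=V_0\sqcup V_1$. Write $|v|\subseteq X$ for the continuum represented by $v\in V$, and put
$$|W|=\bigcup_{v\in W}|v|\quad(W\subseteq V),\qquad \widehat Z=\{v\in V:|v|\cap Z\ne\emptyset\}\quad(Z\subseteq X).$$
Both operations take closed sets to closed sets.

Declare $u,v\in V$ adjacent if they have different types and $|u|\cap|v|\neq\emptyset$. Thus $|u|$ meets $|v|$ exactly when $u$ and $v$ are equal or adjacent. Call this graph $G$.

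**Lemma 3.1.** *The graph $G$ is arboreal.*

*Proof.* The adjacent pairs in $V_0\times V_1$ form a continuous image of the compact set $A_0\cap A_1$. So the edge relation is closed.

For (G1), join a point of $|u|$ to a point of $|v|$ by a path in $X$. Since the interiors of $A_0$ and $A_1$ cover $X$, the path splits into finitely many consecutive pieces, each contained in some $|w|$. This gives a finite walk from $u$ to $v$.

For (G2), take a finite clopen partition $\mathcal P$ of $V$ that refines $\{V_0,V_1\}$ and has mesh less than $1/m$. The compact sets $|P|$, for $P\in\mathcal P$ of a given type, are pairwise disjoint. By Cook's theorem there is a map $\sigma$ of $X$ onto a tree $\Gamma$ such that the sets $\sigma(|P|)$ of a given type are still pairwise disjoint. Enlarge each $\sigma(|P|)$ to a closed set $M_P\subseteq\Gamma$ with finitely many components, keeping this disjointness.

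Let $N$ be the finite bipartite graph whose vertices are the pairs $(P,C)$, with $C$ a component of $M_P$. Two pairs of different types are adjacent if their second coordinates meet.

The graph $N$ has no cycle. Indeed, a shortest cycle has length $j\ge4$ and no chords. If $C_1,\dots,C_j$ are its second coordinates, then the continua $C_1$ and $C_2\cup\dots\cup C_j$ intersect in
$$(C_1\cap C_2)\sqcup(C_1\cap C_j).$$
This set is disconnected, which is impossible in $\Gamma$.

Define $q_m(v)=(P,C)$ when $v\in P$ and $\sigma(|v|)\subseteq C$. This is a homomorphism into $N$. Its fibres are the finitely many closed sets $P\cap\widehat{\sigma^{-1}(C)}$. They are therefore clopen, and have diameter less than $1/m$. ∎

### Construction of the retraction

Let $\mathcal K$ consist of $X$ and all nonempty intersections of subfamilies of $\{K_1,\dots,K_n\}$. It is a finite family of continua. Apply Theorem 2.1 to the following closed sets:

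- the sets $\widehat K$, for $K\in\mathcal K$;
- the sets $V_i\cap\widehat{Y_p}$, for $i=0,1$ and $p$ of type $i$.

We obtain a retraction $\rho$ of $G$ onto a finite connected subgraph $D$. For $v\in D$, put $X_v=|\rho^{-1}(v)|$. These closed sets cover $X$ and satisfy:

**(a)** $|v|\subseteq X_v$ and $\operatorname{diam}X_v<\varepsilon$.

**(b)** If $X_u\cap X_v\ne\emptyset$, then $u$ and $v$ are equal or adjacent.

**(c)** If $K\in\mathcal K$ meets $X_v$, then $K$ meets $|v|$.

For (a), the sets $V_i\cap\widehat{Y_p}$ partition $V$ and are preserved by $\rho$, so each $X_v$ lies in one $Y_p$. Property (b) holds because $\rho$ is a homomorphism. Property (c) holds because $\rho(\widehat K)\subseteq\widehat K$.

Whenever $v\in D$, $K\in\mathcal K$ and $|v|\cap K\neq\emptyset$, choose $t_{v,K}\in|v|\cap K$. Let $T$ be the tree spanned by these points. Since $|D|$ is a continuum, $T\subseteq|D|$. For $v\in D$, define the subtree
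$$T_v=T\cap\bigcup\{|u|:u\in D\text{ is equal or adjacent to }v\}.$$

List the pairs $(X_v,T_v)$, $v\in D$, and $(K,T\cap K)$, $K\in\mathcal K$, as $(C_j,Q_j)$, $1\le j\le s$. For nonempty $J\subseteq\{1,\dots,s\}$, put $C_J=\bigcap_{j\in J}C_j$ and $Q_J=\bigcap_{j\in J}Q_j$. We check two facts.

*First, $T\cap C_J\subseteq Q_J$.* It suffices to show $T\cap X_v\subseteq T_v$. A point of $T\cap X_v$ lies in some $|u|\subseteq X_u$ with $u\in D$. By (b), it lies in $T_v$.

*Second, if $C_J\ne\emptyset$, then $Q_J$ is a tree.* Take $x\in C_J$ and $v$ with $x\in X_v$. Let $K$ be the smallest member of $\mathcal K$ containing $x$. By (c), $t_{v,K}$ is defined. It lies in every member of $\mathcal K$ containing $x$. By (b), it also lies in $T_u$ whenever $x\in X_u$. So $Q_J$ is a nonempty intersection of subtrees of $T$.

Start with $r=\mathrm{id}$ on $T$. Extend $r$ over the nonempty sets $C_J$ one at a time, in order of decreasing cardinality of $J$, maintaining $r(C_J)\subseteq Q_J$. When we reach $C_J$, the part on which $r$ is already defined is the closed set
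$$(T\cap C_J)\cup\bigcup_{J'\supsetneq J}C_{J'}.$$
It is mapped into $Q_J$. Since $Q_J$ is an absolute retract, the extension exists.

The result is a retraction $r:X\to T$ with $r(K)\subseteq K$ for $K\in\mathcal K$ and $r(X_v)\subseteq T_v$ for $v\in D$. If $x\in X_v$, then $r(x)$ lies in some $|u|$ that meets $X_v$. By (a), $d(x,r(x))<2\varepsilon$. ∎

## 4. The two corollaries

*Proof of Corollary 1.* By Theorem A and uniform continuity, choose trees $T_1\subseteq T_2\subseteq\cdots$ and retractions $r_n:X\to T_n$ such that $d(r_n,\mathrm{id})<2^{-n}$ and
$$d(r_k\cdots r_{n-1}r_n,\ r_k\cdots r_{n-1})<2^{-n}\qquad(k<n).$$
The uniform limit $\rho_k=\lim_n r_k\cdots r_n$ is a retraction onto $T_k$. It satisfies $\rho_k=r_k\rho_{k+1}$ and $d(\rho_k,\mathrm{id})\le2^{1-k}$. Hence $x\mapsto(\rho_k(x))_k$ is a continuous injection into $\varprojlim(T_k,r_k|_{T_{k+1}})$. Its image is compact, and is dense because each $\rho_k$ is onto. ∎

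*Proof of Corollary 2.* Suppose the identity of a compact metric space $Y$ is a uniform limit of maps $s_n:Y\to Y_n\subseteq Y$, where each $Y_n$ is a compact absolute retract. Given $f:Y\to Y$, each map $s_nf|_{Y_n}$ has a fixed point. Any limit of a subsequence of these points is fixed by $f$.

By Theorem A, every dendroid satisfies this hypothesis. So do its cone, suspension and two hyperspaces, using the induced maps. Indeed, the cone and suspension of a tree $T$ are contractible polyhedra, and $2^T$ and $C(T)$ are absolute retracts [Wo].

The hypothesis passes to finite products. For a self-map $f$ of an arbitrary product, the closed sets $\{x:f(x)_i=x_i\}$ therefore have the finite intersection property. Compactness gives a fixed point. ∎

## 5. Proof of Theorem B

The first lemma establishes what J. J. Charatonik, W. J. Charatonik and Prajs call the generalized $\varepsilon$-push property.

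**Lemma 5.1.** *Let $X$ be a Kelley dendroid and $\varepsilon>0$. There is $\delta\in(0,\varepsilon]$ such that, whenever $d(a,b)<\delta$, some map $h:X\to X$ satisfies $h(a)=b$ and $d(h,\mathrm{id})<\varepsilon$.*

*Proof.* Otherwise there are sequences $a_n,b_n$ converging to the same point $t$ such that no pair $(a_n,b_n)$ admits such a map.

By Theorem A, take a retraction $r$ onto a tree $T\ni t$ with $d(r,\mathrm{id})<\varepsilon/3$. Take $k:T\to T$ with $d(k,\mathrm{id})<\varepsilon/3$ that sends a neighbourhood of $t$ in $T$ to $t$. Triangulate $T$ so that $t$ is a vertex and all edges have diameter less than $\varepsilon/4$.

We define maps $g_n:T\to X$ edge by edge, moving away from $t$, so that $g_n(u)\to u$ for every vertex $u$. Put $g_n(t)=b_n$. Suppose $e=[u,v]$ is the next edge and $g_n(u)\to u$. The Kelley property gives continua $H_n\ni g_n(u)$ converging to $e$. Choose $g_n(v)\in H_n$ converging to $v$. Map $e$ to a path in $H_n$ from $g_n(u)$ to $g_n(v)$.

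For large $n$, the map $g_n$ moves points by less than $\varepsilon/3$, and $kr(a_n)=t$. Then $h=g_nkr$ sends $a_n$ to $b_n$ and satisfies $d(h,\mathrm{id})<\varepsilon$, a contradiction. ∎

**Lemma 5.2.** *Let $f:Y\to X$ map a continuum into a dendroid, and let $\gamma>0$. There is $\beta>0$ with the following property. If $\pi$ maps $Y$ onto a tree $\Gamma$ with fibres of diameter less than $\beta$, then some map $\bar f:\Gamma\to X$ satisfies $d(\bar f\pi,f)<\gamma$.*

*Proof.* By Theorem A we may assume that $f(Y)$ lies in a tree $T\subseteq X$. Embed $T$ in $\mathbb R^2$ and fix a retraction $R:\mathbb R^2\to T$.

Cover $\Gamma$ by finitely many nonempty open sets $U_j$ whose preimages have diameter less than $\beta$. Choose $y_j\in\pi^{-1}(U_j)$ and a subordinate partition of unity $(\varphi_j)$. Put $\bar f=R\big(\sum_j\varphi_jf(y_j)\big)$. Uniform continuity of $f$, and of $R$ on the convex hull of $T$, gives the estimate when $\beta$ is small. ∎

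**Proposition 5.3.** *A Kelley dendroid $X$ is a retract of every tree-like continuum $Y\supseteq X$.*

*Proof.* A small retraction of $X$ onto a tree extends over $Y$. So there are maps $Y\to X$ whose restrictions to $X$ are arbitrarily close to the identity. We show that they can be improved by small changes.

*Claim.* Let $\varepsilon,\delta$ be as in Lemma 5.1, and let $f:Y\to X$ satisfy $d(f|_X,\mathrm{id})<\delta$. For every $\eta>0$ there is $f':Y\to X$ with $d(f'|_X,\mathrm{id})<\eta$ and $d(f',f)<2\varepsilon$.

To prove this, choose $0<\gamma<\min(\varepsilon,\eta/2)$ with $d(f|_X,\mathrm{id})+3\gamma<\delta$. Choose $g:Y\to X$ with $d(g|_X,\mathrm{id})<\gamma$. By Lemma 5.2 there are a map $\pi$ of $Y$ onto a tree $\Gamma$ and maps $\bar f,\bar g:\Gamma\to X$ such that
$$d(\bar f\pi,f)<\gamma,\qquad d(\bar g\pi,g)<\gamma.$$
On the subtree $\Gamma_0=\pi(X)$, the maps $\bar f$ and $\bar g$ differ by less than $\delta$.

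The set $\Gamma\setminus\Gamma_0$ has finitely many components $C_j$, and each $\overline{C_j}$ meets $\Gamma_0$ in one point $z_j$. Lemma 5.1 gives maps $h_j:X\to X$ with $d(h_j,\mathrm{id})<\varepsilon$ and $h_j(\bar f(z_j))=\bar g(z_j)$.

Define $F=\bar g$ on $\Gamma_0$ and $F=h_j\bar f$ on $\overline{C_j}$. This map is continuous, and $d(F,\bar f)<\varepsilon$. Then $f'=F\pi$ satisfies $d(f',f)<\varepsilon+\gamma$ and $d(f'|_X,\mathrm{id})<2\gamma$. This proves the claim.

Let $\delta_n$ correspond to $\varepsilon=2^{-n}$ in Lemma 5.1. The claim gives maps $f_n:Y\to X$ with $d(f_n|_X,\mathrm{id})<\delta_n$ and $d(f_{n+1},f_n)<2^{1-n}$. Their uniform limit is a retraction. ∎

We next use the following results of [CKRY, Sections 1, 8 and 10].

The morphisms of the family $\mathcal T_{\mathcal{CE}}$ of finite rooted trees are generated by two operations: splitting an edge, and doubling a branch above a vertex. The family $\mathcal T_{\mathcal C}$ also allows attaching a new edge. Both families have amalgamation.

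An inverse sequence $(F_n)$ in either family is *Fraïssé* if, for every morphism $\phi:A\to F_m$, some bonding map $F_n\to F_m$ equals $\phi\psi$ for a morphism $\psi$. The inverse limit of a Fraïssé sequence, modulo its edge relation, is $\mathbf M$ for $\mathcal T_{\mathcal{CE}}$. For $\mathcal T_{\mathcal C}$ it is the Kelley dendroid $|\mathbb T_{\mathcal C}|$.

**Lemma 5.4.** *The dendroid $\mathbf M$ embeds in $|\mathbb T_{\mathcal C}|$.*

*Proof.* Let $S$ be a subtree of a finite rooted tree $F$, containing the root and at least one edge. We have two extension properties.

(i) Every $\mathcal T_{\mathcal C}$-morphism $F'\to F$ restricts to a $\mathcal T_{\mathcal{CE}}$-morphism $S'\to S$ on some rooted subtree $S'\subseteq F'$.

(ii) Every $\mathcal T_{\mathcal{CE}}$-morphism $S'\to S$ extends to a $\mathcal T_{\mathcal C}$-morphism $F'\to F$, where $S'$ is a rooted subtree of $F'$.

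It suffices to check single operations. For (i), keep one copy of $S$, subdivided if one of its edges is split. For (ii), split the same edge of $F$, or double the whole corresponding branch of $F$.

Start with $S_1=F_1$ a single edge, and construct compatible sequences $S_n\subseteq F_n$. At each stage, consider one morphism into an earlier $F_m$ or $S_m$, in the respective family. Amalgamate it with the current bonding map, and use (i) or (ii) to continue the other sequence. Only countably many morphisms arise, so we can treat them all.

Both sequences are then Fraïssé. The set $\varprojlim S_n$ is closed in $\varprojlim F_n$ and carries the induced edge relation. The inclusion therefore induces a continuous injection between the compact quotients. ∎

*Proof of Theorem B.* Every smooth dendroid embeds in $\mathbf M$ [MN], and hence in $|\mathbb T_{\mathcal C}|$ by Lemma 5.4.

Every Kelley dendroid is smooth [Cz]. So Proposition 5.3 and Cook's theorem give (1)⇒(4) and (1)⇒(5). The implication (4)⇒(2) is (P2), (2)⇒(3) is immediate, and (3)⇒(1) is (P3).

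Finally, a retract of a Kelley continuum is Kelley: apply the retraction to the approximating continua in the definition. This gives (5)⇒(1). ∎

## 6. Proof of Theorem C

Let $C\subseteq[0,1]$ be the Cantor set and $\kappa:C\to[0,1]$ a continuous surjection. Put
$$\langle c,t\rangle=(\kappa(c),t,tc)\in\mathbb R^3,\qquad X=\{\langle c,t\rangle:c\in C,\ 0\le t\le1\}.$$
This is the mapping cylinder of $\kappa$. It consists of a spine $I=[0,1]\times\{(0,0)\}$ and teeth $J_c=\{\langle c,t\rangle:0\le t\le1\}$. Every point of $I$ is the base of a tooth, and $X\setminus I\cong C\times(0,1]$.

**$X$ is a dendroid.** It is an arcwise connected continuum, and it has the following property.

> **(∗)** If a subcontinuum $K\not\subseteq J_c$ contains $\langle c,t\rangle$, then it contains $\langle c,s\rangle$ for all $0\le s\le t$.

Indeed, suppose $\langle c,s\rangle\notin K$ for some $0<s<t$. For every sufficiently small clopen neighbourhood $U$ of $c$, the continuum $K$ misses the boundary of $\{\langle c',s'\rangle:c'\in U,\ s'>s\}$. It therefore lies in this open set. Shrinking $U$ gives $K\subseteq J_c$, a contradiction. The case $s=0$ follows because $K$ is closed.

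A subcontinuum missing $I$ is thus an interval in one tooth. A subcontinuum $K$ meeting $I$ is a union of initial segments of teeth. In that case $K\cap I$ is the projection of $K$ to $I$, so it is an interval. From this description, the intersection of any two subcontinua is connected.

**$X$ is Kelley.** Let $x_n=\langle c_n,t_n\rangle\to x\in K$. It suffices to find the required continua along a further subsequence of any given subsequence. So assume $(c_n,t_n)\to(c,t)$.

The set $H=\{s:\langle c,s\rangle\in K\}$ is a closed interval containing $t$. It contains $0$ if $K$ meets $I$. Let $H_n$ be the convex hull of $H\cup\{t_n\}$, and put $M_n=\{\langle c_n,s\rangle:s\in H_n\}$.

If $K$ misses $I$, take $K_n=M_n$. Otherwise let $K_n$ be the union of $K$, $M_n$, and the segment of $I$ from $\langle c,0\rangle$ to $\langle c_n,0\rangle$. In both cases $K_n$ is a continuum containing $x_n$, and $K_n\to K$.

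**No confluent map of $X$ onto a tree has all fibres of diameter less than $1/3$.** Suppose $f$ is such a map. Let $a,b$ be the ends of $I$, and let $A\subseteq f(I)$ be the arc from $f(a)$ to $f(b)$.

The images of the two closed outer thirds of $I$ are disjoint closed sets, and both meet $A$. So they omit infinitely many points of $A$. Choose an omitted point $z$ that is not a branch point of the tree. Then $z=f(w)$ for some $w$ in the middle third of $I$.

Let $J$ be a tooth based at $w$. By the bound on fibres, $f(J)$ misses $f(a)$ and $f(b)$, and the image of the tip of $J$ is outside $f(I)$. The arc from $z$ to that image lies in $f(J)$, so it leaves $A$ at an interior point $v$ of $A$. Thus $v\in f(J)$ is a branch point, and $v\ne z$.

Choose a simple triod $Q$ centred at $v$ and missing $z$. Let $P$ be a component of $f^{-1}(Q)$ that meets $J$. Since $w\notin P$, (∗) gives $P\subseteq J$. By confluence $f(P)=Q$, so $P$ is an arc.

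Choose a shortest subarc $P'\subseteq P$ whose ends map to two different tips of $Q$. No interior point of $P'$ maps to a tip, and some interior point $y$ maps to $v$.

Let $Q'$ be the leg of $Q$ from $v$ to the third tip. The component of $f^{-1}(Q')$ containing $y$ lies in $P$ and misses both ends of $P'$. Hence it lies in the interior of $P'$, and its image misses the third tip. This contradicts confluence.

**Conclusion.** In an inverse limit of trees $T_n$ with confluent bonding maps, the diameters of the fibres of the projections tend uniformly to zero. The projections are also confluent. To see this, take a continuum $Q_n\subseteq T_n$ and a point $(x_j)$ of the limit with $x_n\in Q_n$. For $j\ge n$, let $Q_{j+1}$ be the component of the preimage of $Q_j$ containing $x_{j+1}$. The inverse limit of the $Q_j$ is a continuum through $(x_j)$ that projects onto $Q_n$.

Therefore $X$ is not homeomorphic to such an inverse limit. ∎

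By Theorem B, this $X$ is nevertheless an absolute retract for hereditarily unicoherent continua. So the converse of (P1) fails even for dendroids.
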